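\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\bC}{\mathbf C}\newcommand{\cN}{\mathcal N}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rank}{\operatorname{rank}}

\title{Quasi Jacobi forms on the Tate curve:\\
algebraic independence of $p$-adic values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound from below the transcendence degree of the values of quasi Jacobi
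forms over a $p$-adic field. Let $q,a_1,\dots,a_r$ be multiplicatively
independent algebraic numbers with $0<|q|<1$. The three Eisenstein series, the
Weierstrass function and the logarithmic theta derivative take $2r+3$ values
at these points, and we prove that at least $r+2$ of them are algebraically
independent. For a single point, Nesterenko's bound three therefore rises to
four outside a group of rank at most two. For forms of integral index we
obtain the same bound at arbitrary points satisfying a weak Diophantine
condition. We also show that $r\ge3$ independent algebraic points of an
elliptic curve with multiplicative reduction give at least $r-1$ algebraically
independent values of the sigma function. The proofs rest on a criterion for
injective matrices that lie close to matrices of small rank. They are valid
over $\C$ as well.
\end{abstract}

\section{Introduction}

\subsection{The independence problem}

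The Gauss-Manin connection in disguise attaches algebraic vector fields to a
moduli problem, and modular objects appear as their distinguished solutions.
The arithmetic question behind this construction is whether the values of a
solution are as independent as its components. For elliptic curves the
solution is $(E_2,E_4,E_6)$. Nesterenko \cite{Nes} proved that at least three
of $q,E_2(q),E_4(q),E_6(q)$ are algebraically independent, for every $q$ in
the punctured unit disc of $\C$ or of $\C_p$.

The next case is an elliptic curve with a second marked point. Its solutions
are quasi Jacobi forms, of index zero in \cite{CMVL} and of integral index in
\cite{Cao}. Their expansions make sense on a $p$-adic Tate curve, and one
expects every independent point to contribute new transcendental numbers. We
prove a lower bound that increases by one with each point.

\subsection{The generators}

Throughout, $k$ is a finite extension of $\Q_p$ and $\bC=\C_p$, or else
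$k=\bC=\C$. We replace $k$ by a finite extension whenever this is convenient.
Algebraicity and transcendence degree refer to $\Q$. Fix $q\in k$ with
$0<|q|<1$, and write $E_2,E_4,E_6$ for the values at $q$ of the normalized
Eisenstein series. Put $\partial=x\,\mathrm d/\mathrm dx$ and
\begin{equation}\label{eq:gens}
\begin{gathered}
\theta(x)=\sum_{m\in\Z}(-1)^mq^{m(m-1)/2}x^m,\qquad
h(x)=-\frac{\theta(x)^2}{x\prod_{m\ge1}(1-q^m)^6},\\
L=\frac{\partial\theta}{\theta}-\frac12,\qquad
X(x)=\frac{E_2}{12}+\sum_{m\in\Z}\frac{q^mx}{(1-q^mx)^2},\qquad Y=\partial X.
\end{gathered}
\end{equation}
The zeros of $\theta$ are the points of $q^\Z$, and they are simple. Over $\C$,
the functions $X,Y,L,E_2,E_4,h$ agree up to constant factors with the
pullbacks of the six coordinates $a,b,c,t_1,t_2,h$ in
\cite[Theorem~1.2]{Cao}. The vector field $\mathsf R_z$ of that paper becomes
\begin{equation}\label{eq:ode}
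\partial X=Y,\qquad \partial Y=6X^2-\frac{E_4}{24},\qquad
\partial L=\frac{E_2}{12}-X,\qquad \partial h=2Lh.
\end{equation}
We also use
\begin{equation}\label{eq:shift}
\begin{gathered}
Y^2=4X^3-\frac{E_4}{12}X+\frac{E_6}{216},\qquad
X(x^{-1})=X(x),\qquad L(x^{-1})=-L(x),\\
\theta(qx)=-x^{-1}\theta(x),\qquad X(qx)=X(x),\qquad L(qx)=L(x)-1.
\end{gathered}
\end{equation}
These classical identities, and the addition formulas quoted later, are
identities of $q$-expansions and hence hold over $k$; compare
\cite[Chapter~V]{Sil}.

\subsection{Index zero at algebraic points}

In the first theorem $q$ is arbitrary.

\begin{theorem}\label{thm:A}
Let $a_1,\dots,a_n\in k^\times$ be multiplicatively independent algebraic
numbers, with $n\ge1$. Then
\[
\trdeg\Q\bigl(E_2,E_4,E_6,\ X(a_i),L(a_i)\ :\ a_i\notin q^\Z\bigr)\ge n+1 .
\]
\end{theorem}

When $q$ is algebraic it may be taken as one of the $a_i$, and it then adds no
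generator to the field.

\begin{corollary}\label{cor:A}
Suppose that $q$ is algebraic.
\begin{enumerate}
\item If $q,a_1,\dots,a_r$ are multiplicatively independent algebraic numbers,
then at least $r+2$ of the $2r+3$ numbers
\[
E_2,\ E_4,\ E_6,\ X(a_1),\ L(a_1),\ \dots,\ X(a_r),\ L(a_r)
\]
are algebraically independent.
\item There is an algebraic number $a_*\ne0$, depending on $q$, such that
\[
\trdeg\Q\bigl(E_2,E_4,E_6,X(a),L(a)\bigr)\ge4
\]
for every algebraic $a\in\bC^\times$ having no positive power in
$q^\Z a_*^\Z$.
\end{enumerate}
\end{corollary}

For example, (1) applies in $\Q_p$ to $q=p$ and any $r$ other primes.

\subsection{Integral index and the boundary unit}

After adjoining the coordinate $h$, of index one, we no longer need algebraic
points. Let $\gamma_1,\dots,\gamma_\rho\in k^\times$ generate a group $\Gamma$,
and write $\gamma^l=\prod\gamma_i^{l_i}$. Assume that, for some constant $C$,
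\begin{equation}\label{eq:dio}
|\gamma^l-1|\ge\exp\bigl(-C\max_i|l_i|_\infty^2\bigr)
\qquad\text{for all }0\ne l\in\Z^\rho .
\end{equation}
This holds for multiplicatively independent algebraic numbers, by Liouville's
inequality. For $\lambda\in k^\times$ put
\[
K_0=\Q\bigl(\lambda^4E_4,\ \lambda^6E_6,\ \lambda^2X(\gamma),\
\lambda^{-2}h(\gamma)\bigr),\qquad
K_1=K_0\bigl(\lambda^2E_2,\ \lambda L(\gamma)\bigr),
\]
where $\gamma$ runs through $\Gamma\setminus q^\Z$. The choice of $\lambda$ is
the choice of a holomorphic differential on the curve.

\begin{theorem}\label{thm:B}
Assume \eqref{eq:dio}. For every $q$ and every $\lambda$ the following hold.
\begin{enumerate}
\item If $\rho\ge2$, then $\trdeg K_1\ge\rho+1$.
\item If $\rho\ge3$, then $\trdeg K_0\ge\rho-1$.
\end{enumerate}
\end{theorem}

If $\Gamma$ is generated by $q$ and $r$ further points, (1) again gives $r+2$.
For another application, let $\mathcal E:y^2=4t^3-g_2t-g_3$ be an elliptic
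curve over a number field contained in $k$, with multiplicative reduction if
$k$ is $p$-adic. After enlarging $k$, choose $q$ and $\lambda$ so that
$x\mapsto(\lambda^2X(x),\lambda^3Y(x))$ identifies $k^\times/q^\Z$ with
$\mathcal E(k)$.

\begin{corollary}\label{cor:B}
Let $\gamma_1,\dots,\gamma_r\in k^\times$ lift linearly independent algebraic
points of $\mathcal E$, with $r\ge3$. Then at least $r-1$ of the numbers
\[
\lambda^{-2}h(\gamma_i)\quad(1\le i\le r),\qquad
\lambda^{-2}h(\gamma_i\gamma_j)\quad(1\le i<j\le r)
\]
are algebraically independent.
\end{corollary}

On the formal group, $-\lambda^{-2}h$ is the square of the $p$-adic sigma
function of Mazur and Tate \cite{MT}, whose logarithm enters the $p$-adic
height. Over $\C$, its negative reciprocal is the unit of
\cite[Theorem~1.4(3)]{Cao} that compares the smoothing parameter of a nodal
genus two curve with its Fourier-Jacobi parameter.

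\subsection{Earlier work and scope}

Chudnovsky \cite{Chu} proved that two of $E_2,E_4,E_6$ are algebraically
independent, and Bertrand \cite{Ber} proved this for $p$-adic Tate curves. The
Mahler-Manin theorem \cite{BDGP} and Nesterenko's theorem followed. Large
transcendence degrees for exponential, elliptic, zeta and sigma functions are
studied in \cite{Chu,Phi,Wal,Diaz}. We have not found Theorems~\ref{thm:A}
and~\ref{thm:B} in this literature.

Over $\C$, Andr\'e's generalized period conjecture for $1$-motives \cite{Bert}
predicts that all $2r+3$ numbers in Corollary~\ref{cor:A} are independent. A
proof of Schanuel's conjecture and of far reaching results on periods was
announced in December 2026 \cite{OAI}. We know that work only through the
accounts \cite{Law,Wang,Xiang}. If it covers $1$-motives over transcendental
base fields, as seems likely, it contains the complex case of our theorems in
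stronger form. The method described in those accounts uses complex Hodge
structures, and we know of no $p$-adic counterpart. We therefore claim novelty
for the $p$-adic case, and keep the complex case because the same proof gives
it. We do not reach the expected transcendence degree. In particular, for
$r=1$ we do not exclude the exceptional number $a_*$.

Our only deep input is Philippon's criterion \cite{Phi}. We apply it to a
matrix of derivatives of $Z$ theta functions of index $I$. Their Laurent
coefficients have Gaussian decay, so the matrix lies at distance about
$\exp(-Z^2/I)$ from one of much smaller rank. Several of the ideas involved
have a history. Working with the matrix follows Laurent's interpolation
determinants \cite{Lau}, and Hankel determinants of theta series were used by
B\'ezivin \cite{Bez}. Our tensor powers are a form of the device of redundant
variables of Philippon and Waldschmidt. The gain from Gaussian decay is that of
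the periodic Schwarz lemmas of Bertrand and Waldschmidt.
Lemma~\ref{lem:ladder} plays the role of the Baker-Coates-Anderson argument.

\subsection{Organization}

Section~\ref{sec:criterion} proves the criterion for matrices.
Section~\ref{sec:laurent} verifies its analytic hypotheses for Laurent series
of Gaussian decay. Section~\ref{sec:zero} treats index zero, and
Section~\ref{sec:index} treats integral index.

\section{A criterion for matrices}\label{sec:criterion}

We pass from a sequence of matrices to a sequence of small polynomials, to
which Philippon's criterion applies.

From now on $D$ is a large integer. The letters $C$ and $c$ denote positive
constants independent of $D$, which may change from line to line. For indices
and exponents, $|\cdot|$ is the ordinary absolute value. The norm of a vector
is the maximum of the absolute values of its entries, and
$\|M\|=\max_i\sum_j|M_{ij}|$ for a matrix. Thus $\|Mz\|\le\|M\|\,\|z\|$ and
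$\|M\otimes M'\|=\|M\|\,\|M'\|$.

Fix a finite tuple $\xi$ of elements of $k$. The \emph{length} of a polynomial
over $\Z$ is the sum of the ordinary absolute values of its coefficients. A
number has \emph{type} $(d,H)$ if it equals $Q(\xi)$ for a polynomial $Q$ over
$\Z$ of degree at most $d$ and length at most $e^H$.

\subsection{Philippon's criterion}

Let $\kappa\ge0$ be an integer, and let $0<\delta\le\sigma<u\le v$ satisfy
\begin{equation}\label{eq:exponents}
(\kappa+2)u>\sigma+\kappa\delta+(\kappa+1)v .
\end{equation}

\begin{theorem}[Philippon]\label{thm:phil}
Suppose that for every large $D$ there is a number $\zeta_D$ of type
$(D^\delta,D^\sigma)$ with $\exp(-D^v)\le|\zeta_D|\le\exp(-D^u)$. Then
$\trdeg\Q(\xi)\ge\kappa+1$.
\end{theorem}

This is the case of one polynomial for each $D$ in
\cite[Th\'eor\`eme~2.11]{Phi}, which holds at every place of $\Q$. The four
functions occurring there are taken to be constant multiples of
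$D^\delta,D^\sigma,D^u,D^v$, and the inequality required of them follows from
\eqref{eq:exponents}. The lower bound on $|\zeta_D|$ shows that the polynomial
has no zero within distance $\exp(-2D^v)$ of $\xi$.

\subsection{Tensor powers}

\begin{proposition}\label{prop:criterion}
Keep the exponents of \eqref{eq:exponents}, and let $\eta>0$. Suppose that for
every large $D$ there is a matrix $M$ over $k$ with $Z$ columns,
$\log Z\le D^\sigma$, having the following properties.
\begin{enumerate}
\item Its entries have type $(D^\delta,D^\sigma)$.
\item $\|Mz\|\ge\exp(-D^v)\|z\|$ for every $z\in k^Z$.
\item $M=M'+M''$ over $k$, with $\rank M'\le ZD^{-\eta}$ and
$\|M''\|\le\exp(-D^u)$.
\end{enumerate}
Then $\trdeg\Q(\xi)\ge\kappa+1$.
\end{proposition}

\begin{proof}
Fix an integer $s$ with $s\eta>u$. By (1) and (3), both $\|M\|$ and $\|M'\|$
are at most $\exp(CD^\sigma)$. Replacing one tensor factor at a time gives
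\[
\|M^{\otimes s}-M'^{\otimes s}\|\le\exp(CD^\sigma-D^u).
\]
The image $V$ of $M'^{\otimes s}$ has dimension at most $Z^sD^{-s\eta}$. It
contains the vectors $M'^{\otimes s}z$ with $z\in\{0,1\}^{Z^s}$, all of norm at
most $\exp(CD^\sigma)$. Since $k$ is locally compact, comparison of volumes
covers the ball of this radius in $V$ by at most $\exp(CD^u\dim V)$ sets of
diameter at most $\exp(-D^u)$. For large $D$ this number is less than
$2^{Z^s}$. Two of the $2^{Z^s}$ choices of $z$ therefore lead to the same set.
Their difference is a nonzero vector $z$ with entries in $\{0,\pm1\}$ such that
\[
\|M^{\otimes s}z\|\le\exp(CD^\sigma-D^u).
\]
Applying (2) in each tensor factor gives $\|M^{\otimes s}z\|\ge\exp(-sD^v)$.
A coordinate of $M^{\otimes s}z$ of largest absolute value satisfies both
bounds and has type $(sD^\delta,2sD^\sigma)$. As \eqref{eq:exponents} is
strict, we may slightly increase $\delta,\sigma,v$ and decrease $u$ to absorb
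the constants. Theorem~\ref{thm:phil} then applies.
\end{proof}

\section{Laurent series of Gaussian decay}\label{sec:laurent}

We verify conditions (2) and (3) of Proposition~\ref{prop:criterion} for
matrices of derivatives of Laurent series. All estimates use only the triangle
inequality and the bound $|1/t!|\le C^t$ in $k$, so the $p$-adic and complex
cases are treated together.

\subsection{Interpolation}

Let $x_1,\dots,x_P\in\bC^\times$ and $B\ge1$ satisfy $e^{-B}\le|x_i|\le e^B$
and $|x_i-x_j|\ge e^{-B}$ for $i\ne j$. Let $T\ge1$ and $m=PT$, and let $\cN$
be a set of $m$ consecutive integers containing $0$.

\begin{lemma}\label{lem:vandermonde}
The square matrix $V=(\nu^tx_i^\nu)$, with rows indexed by $1\le i\le P$,
$0\le t<T$ and columns indexed by $\nu\in\cN$, is invertible. The entries of
$V^{-1}$ are at most $\exp(Cm(B+\log m))$ in absolute value, where $C$ depends
only on $\bC$.
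\end{lemma}

\begin{proof}
Call a quantity admissible if it satisfies a bound of this form. Let
$f=\sum_{\nu\in\cN}f_\nu x^\nu$ satisfy $|\partial^tf(x_i)|\le1$ for all $i$
and all $t<T$. It suffices to show that every $f_\nu$ is admissible.

Put $\nu_0=\min\cN$, so that $g=x^{-\nu_0}f$ is a polynomial of degree less
than $m$. Its Taylor coefficients of order $t<T$ at $x_i$ are
\[
\frac{g^{(t)}(x_i)}{t!}
=\frac{x_i^{-\nu_0-t}}{t!}\,
\Bigl(\prod_{j=0}^{t-1}(\partial-\nu_0-j)f\Bigr)(x_i),
\]
and these are admissible. Put $W_i=\prod_{j\ne i}(x-x_j)^T$. The Taylor series
of $1/W_i$ in $y=x-x_i$ is majorized by $(e^B/(1-e^By))^m$, so its first $T$
coefficients are at most $(2e^B)^{2m}$. Hermite's formula reads
$g=\sum_iW_ig_i$, where $g_i$ is the Taylor polynomial of $g/W_i$ at $x_i$ of
degree less than $T$. The absolute values of the coefficients of
$W_i(x-x_i)^t$ have sum at most $(1+e^B)^m$. Hence the coefficients of $g$ are
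admissible.
\end{proof}

\subsection{The matrix of derivatives}

For each large $D$, let $Z,I,T$ be positive integers and $R$ a real number,
with $R\to\infty$ as $D\to\infty$. Let $\Sigma\subset k^\times$ be finite, and
let $\varphi_i=\sum_{\nu\in\Z}\varphi_{i,\nu}x^\nu$, $1\le i\le Z$, be Laurent
series over $k$. Put
\[
U=\frac{Z^2}{I},\qquad B=\frac{Z}{IR}.
\]
We make four assumptions.
\begin{enumerate}
\item[(a)] $R\le Z$, \ $\log Z\le B$, \ $T\log Z\le U/R^2$, \ and
$ZR\le T|\Sigma|\le CZR$.
\item[(b)] For distinct $x,x'\in\Sigma$, one has $e^{-CB}\le|x|\le e^{CB}$ and
$|x-x'|\ge e^{-CB}$.
\item[(c)] $|\varphi_{i,\nu}|\le\exp(CU/R^2-c\nu^2/I)$ for all $i,\nu$.
\item[(d)] $\max_\nu|\sum_iz_i\varphi_{i,\nu}|\ge e^{-CU}\|z\|$ for all
$z\in k^Z$.
\end{enumerate}
Let $H$ be the matrix $(\partial^t\varphi_i(x))$, with rows indexed by
$x\in\Sigma$, $0\le t<T$ and columns indexed by $i$.

\begin{proposition}\label{prop:analytic}
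For large $D$ the following hold.
\begin{enumerate}
\item $H=H'+H''$, with $\rank H'\le3Z/\sqrt R$ and $\|H''\|\le e^{-cU/R}$.
\item $\|Hz\|\ge e^{-CU}\|z\|$ for all $z\in k^Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $H=\sum_\nu H_\nu$, where $H_\nu=(\nu^tx^\nu\varphi_{i,\nu})$ has rank at
most one. Suppose $|\nu|\ge Z/\sqrt R$. Since $T\log|\nu|\le T\log T+|\nu|$
and $\log T\le C\log Z$, assumptions (a)--(c) give
\[
\|H_\nu\|\le\exp\bigl(CU/R^2+CB|\nu|-c\nu^2/I\bigr).
\]
In this range $\nu^2/I\ge U/R$ and $\nu^2/I\ge\sqrt R\,B|\nu|$. As
$R\to\infty$, the last term in the exponent dominates the other two. Summing
over $\nu$, we obtain
\begin{equation}\label{eq:tail}
\sum_{|\nu|>\nu_1}\|H_\nu\|\le\exp(-c\nu_1^2/I)
\qquad\text{whenever }\nu_1\ge Z/\sqrt R .
\end{equation}
Taking $\nu_1=Z/\sqrt R$ proves (1).

For (2), let $\|z\|=1$ and $G=\sum_iz_i\varphi_i=\sum_\nu G_\nu x^\nu$. By (d),
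some coefficient satisfies $|G_\nu|\ge e^{-CU}$, and (c) forces $|\nu|\le CZ$
for this coefficient. Choose $m=T|\Sigma|$ consecutive integers $\cN$ that
include all integers of absolute value at most $ZR/3$. For large $D$ they
include $\nu$. Then
\[
Hz=V(G_\nu)_{\nu\in\cN}+\sum_{\nu\notin\cN}H_\nu z,
\]
where $V$ is the matrix of Lemma~\ref{lem:vandermonde} for $\Sigma$. We have
$m(CB+\log m)\le CZRB=CU$, so the first term has norm at least $e^{-CU}$. By
\eqref{eq:tail}, the second has norm at most $\exp(-cUR^2)$. This proves (2).
\end{proof}

\begin{corollary}\label{cor:machine}
Assume \textup{(a)--(d)}. Suppose that $R=D^\eta$, $Z\le D^C$ and
$cD^\omega\le U\le CD^\omega$, with fixed $\eta,\omega>0$. Suppose that there
is an invertible diagonal matrix $\Delta$ over $k$, with
$\bigl|\log|\Delta_{jj}|\bigr|\le CU/R^2$, such that the entries of $\Delta H$
have type $(D^\delta,D^\sigma)$, where $0<\delta\le\sigma$. If an integer
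$\kappa\ge0$ satisfies
\begin{equation}\label{eq:final}
\omega-\sigma-\kappa\delta>(3\kappa+5)\eta,
\end{equation}
then $\trdeg\Q(\xi)\ge\kappa+1$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:criterion} to $M=\Delta H$, with $u=\omega-2\eta$,
$v=\omega+\eta$, and $\eta/3$ in place of $\eta$. Its conditions (2) and (3)
follow from Proposition~\ref{prop:analytic}, and \eqref{eq:exponents} is
\eqref{eq:final}.
\end{proof}

\section{Quasi Jacobi forms of index zero}\label{sec:zero}

We prove Theorem~\ref{thm:A}. The columns are products of translates of
$\theta$, and the rows are derivatives at powers of $q$. Translation by $q$
multiplies a quotient of two translates by an algebraic number. Thus a long
range of powers of $q$ increases the length of the entries but not their
degree.

\subsection{The auxiliary functions}

Put $b_0=-1$. For $1\le i\le n$, put $b_i=a_i$ if $a_i\notin q^\Z$, and
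$b_i=-a_i$ otherwise. No $b_i$ lies in $q^\Z$. Define
\[
\theta_i(x)=\frac{\theta(b_ix)}{\theta(b_i)},\qquad
f_i=\frac{\theta_i}{\theta_0},\qquad g_i=-\frac1{b_i},
\]
and write $X_i,Y_i,L_i$ for $X(b_ix),Y(b_ix),L(b_ix)$. The numbers
$g_1,\dots,g_n$ are algebraic and multiplicatively independent. By
\eqref{eq:shift},
\begin{equation}\label{eq:translate}
\theta_0(q^jx)=x^{-j}q^{-j(j-1)/2}\theta_0(x),\qquad
f_i(q^jx)=g_i^jf_i(x),\qquad L_i(q^jx)=L_i(x)-j.
\end{equation}

Let $\xi_*$ be an algebraic integer generating $\Q(g_1,\dots,g_n)$, and let
$\xi$ consist of $\xi_*,E_2,E_4$ and the numbers $X(b_i),Y(b_i),L(b_i)$ for
$0\le i\le n$. If $b_i\in-q^\Z$, then \eqref{eq:shift} shows that $Y(b_i)=0$,
that $L(b_i)\in\Z$, and that $X(b_i)$ is a root of the Weierstrass cubic. Hence
every entry of $\xi$ is algebraic over the field in Theorem~\ref{thm:A}.

Fix a small $\eta>0$, and set
\[
I=(n+3)D,\quad Z=D^{n+2},\quad R=D^\eta,\quad
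J=\lceil D^{n+1-\eta}\rceil,\quad T=\lceil D^{1+2\eta}\rceil .
\]
Up to constant factors, $U$ is $D^{2n+3}$ and $B$ is $D^{n+1-\eta}$. Take
$\Sigma=\{q^j:0\le j<J\}$. Assumptions (a) and (b) are immediate. The $Z$
functions are
\begin{equation}\label{eq:columns}
\varphi_{\mu,\alpha,\beta}=\theta_0^I\,f^\mu\,X_0^\alpha L_0^\beta,\qquad
f^\mu=\prod_{i=1}^nf_i^{\mu_i},\qquad 0\le\mu_1,\dots,\mu_n,\alpha,\beta<D.
\end{equation}

\begin{lemma}\label{lem:decay}
The functions \eqref{eq:columns} are Laurent series over $k$ whose coefficients
of $x^\nu$ are at most $\exp(CI-c\nu^2/I)$. In particular \textup{(c)} holds.
\end{lemma}

\begin{proof}
We have
\[
\theta_0f_i=\theta_i,\qquad \theta_0L_0=\partial\theta_0-\tfrac12\theta_0,
\qquad
\theta_0^2X_0=\tfrac{E_2}{12}\theta_0^2+(\partial\theta_0)^2
-\theta_0\,\partial^2\theta_0 .
\]
Since $\sum\mu_i+2\alpha+\beta\le I$, each function is a combination of at most
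$C^I$ products, with coefficients at most $C^I$. Each product has $I$ factors
chosen among $\theta_0,\dots,\theta_n,\partial\theta_0,\partial^2\theta_0$. The
coefficients of these finitely many series are at most $Ce^{-2c\nu^2}$. If
$\nu_1+\dots+\nu_I=\nu$, then $\sum\nu_j^2\ge\nu^2/I$. The coefficient of
$x^\nu$ in a product is therefore at most
$e^{-c\nu^2/I}(C\sum_je^{-cj^2})^I$.
\end{proof}

\subsection{Quantitative linear independence}

We separate the functions \eqref{eq:columns} by their behavior under
$x\mapsto q^jx$.

\begin{lemma}\label{lem:independent}
The functions \eqref{eq:columns} satisfy \textup{(d)}.
\end{lemma}

\begin{proof}
Let $G=\sum z_{\mu,\alpha,\beta}\varphi_{\mu,\alpha,\beta}$ with $\|z\|=1$, and
let $S$ be the largest absolute value of a Laurent coefficient of $G$. Call a
quantity small if it is at most $S^{1/2}e^{CU}$. We show that $1$ is small.

The geometric mean of $S$ and the bound of Lemma~\ref{lem:decay} gives
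$|G_\nu|\le S^{1/2}\exp(CI-c\nu^2/I)$. Hence $G(x)$ is small whenever
$\bigl|\log|x|\bigr|\le CD^{n+1}$.

Fix a closed disc $\mathbb D\subset\bC^\times$ of positive radius on which no
$\theta_i$ vanishes. Let $x\in\mathbb D$ and $0\le j<D^{n+1}$. By
\eqref{eq:translate} we have $|\theta_0(q^jx)|\ge c$. The following quantity is
therefore small:
\[
\frac{G(q^jx)}{\theta_0(q^jx)^I}
=\sum_\mu(g^\mu)^jf^\mu(x)\sum_\beta A_{\mu,\beta}(x)\bigl(L_0(x)-j\bigr)^\beta
=\sum_\mu\sum_{t<D}e_{\mu,t}(x)\,j^t(g^\mu)^j .
\]
Here $A_{\mu,\beta}=\sum_\alpha z_{\mu,\alpha,\beta}X_0^\alpha$, and the
$e_{\mu,t}$ are defined by expanding in powers of $j$.

By Liouville's inequality, the $D^n$ numbers $g^\mu$ satisfy the hypotheses of
Lemma~\ref{lem:vandermonde} with $CD$ in place of $B$. Apply that lemma with
multiplicity $D$ to the transposed matrix. The loss is $\exp(CD^{n+2})$, so
every $e_{\mu,t}(x)$ is small. For an indeterminate $W$ we have
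\[
f^\mu(x)\sum_\beta A_{\mu,\beta}(x)W^\beta
=\sum_{t<D}e_{\mu,t}(x)\bigl(L_0(x)-W\bigr)^t .
\]
The functions $L_0$ and $1/f_i$ are bounded on $\mathbb D$. Thus
$A_{\mu,\beta}$ is small throughout $\mathbb D$.

Finally, $X_0$ is not constant, so $X_0(\mathbb D)$ contains a fixed disc. By
Cauchy's inequalities, the coefficients of a polynomial of degree less than $D$
are at most $C^D$ times its supremum on that disc. Hence every
$z_{\mu,\alpha,\beta}$ is small, and $S\ge e^{-CU}$.
\end{proof}

\subsection{Degrees and lengths}

Choose a positive integer $d$ such that $dg_i\in\Z[\xi_*]$ for all $i$. Let
$\Delta$ multiply the rows of $H$ at the point $q^j$ by
\[
24^T\,d^{\,nDJ}\,q^{Ij(j-1)/2}.
\]
The logarithm of the absolute value of this number is
$O(T+DJ+IJ^2)=O(U/R^2)$.

\begin{lemma}\label{lem:type}
For large $D$, the entries of $\Delta H$ have type $(D^{1+3\eta},D^{n+2})$.
\end{lemma}

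\begin{proof}
We have $\partial^t\varphi_{\mu,\alpha,\beta}=\theta_0^If^\mu P_t$, where
$P_0=X_0^\alpha L_0^\beta$ and
\[
P_{t+1}=\Bigl(I\bigl(L_0+\tfrac12\bigr)+\sum_i\mu_i(L_i-L_0)\Bigr)P_t
+\partial P_t .
\]
By \eqref{eq:ode} and induction on $t<T$, the function $24^tP_t$ is a
polynomial over $\Z$ in $E_2,E_4$ and the $X_i,Y_i,L_i$. Its degree is at most
$2D+t$ and its length is at most $(CT)^t$. At $x=q^j$ we substitute $X(b_i)$,
$Y(b_i)$ and $L(b_i)-j$. This preserves the bound on the degree and multiplies
the length by at most $J^{2D+T}$.

The factor $\theta_0(q^j)^I$ is cancelled by $\Delta$. The number
$d^{\,nDJ}f^\mu(q^j)=d^{\,nDJ}(g^\mu)^j$ is a product of $nDJ$ elements taken
from a fixed finite subset of $\Z[\xi_*]$. After reduction by the minimal
polynomial of $\xi_*$, it has bounded degree and length at most $e^{CDJ}$. The
entries thus have type $(CT,\,C(DJ+T\log D))$, which gives the assertion.
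\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Corollary~\ref{cor:machine} with
\[
\omega=2n+3,\qquad \delta=1+3\eta,\qquad \sigma=n+2,\qquad \kappa=n.
\]
The left side of \eqref{eq:final} is $1-3n\eta$. The inequality holds for small
$\eta$, and so $\trdeg\Q(\xi)\ge n+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
For (1), apply the theorem to the $r+1$ numbers $q,a_1,\dots,a_r$.

For (2), call an algebraic number $a$ exceptional if it is multiplicatively
independent of $q$ and the asserted inequality fails. By Nesterenko's theorem,
$E_2,E_4,E_6$ are algebraically independent. Hence $X(a)$ and $L(a)$ are
algebraic over $\Q(E_2,E_4,E_6)$ when $a$ is exceptional. If no number is
exceptional, take $a_*=1$. Otherwise let $a_*$ be exceptional. An exceptional
$a$ with no positive power in $q^\Z a_*^\Z$ would contradict (1) for $r=2$.
\end{proof}

\section{Quasi Jacobi forms of integral index}\label{sec:index}

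We prove Theorem~\ref{thm:B}. Rows and columns are now both indexed by
derivatives at points of $\Gamma$, so that $H$ is a Hankel matrix of theta
values.

The elements of $\Gamma$ that are torsion modulo $q^\Z$ form a subgroup of rank
at most one. Since $\rho\ge2$, some nonzero homomorphism $\Gamma\to\Z$ vanishes
on this subgroup. Replace the $\gamma_i$ by $\rho$ independent elements on
which the homomorphism is positive. This preserves \eqref{eq:dio} and can only
shrink $K_0$ and $K_1$. Now $\gamma^\epsilon$ has infinite order modulo $q^\Z$
for every nonzero $\epsilon\in\{0,1\}^\rho$.

\subsection{The addition formula}

Choose $w\in k$ with $w^2=q$, and put
\[
\vartheta(x)=\frac{\theta(-wx)}{\theta(-w)}
=\frac1{\theta(-w)}\sum_{\nu\in\Z}w^{\nu^2}x^\nu,\qquad
\ell(x)=\frac{\partial\vartheta}{\vartheta}(x)=L(-wx)+\frac12 .
\]
The zeros of $\vartheta$ have order two modulo $q^\Z$, and
$\vartheta(\pm\gamma^\epsilon)\ne0$ for all $\epsilon\in\{0,1\}^\rho$. Put
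$S_\pm(x)=\vartheta(x)^2\pm\vartheta(-x)^2$. Separating the terms of the
product according to the parity of the exponent of $x$ gives Jacobi's formula
\begin{equation}\label{eq:jacobi}
\vartheta(\pm xy)\,\vartheta(\pm x/y)
=\frac{S_+(x)S_+(y)}{2S_+(1)}\pm\frac{S_-(x)S_-(y)}{2S_-(1)} .
\end{equation}
The denominators are nonzero multiples of the squares of $\sum_mq^{m^2}$ and
$\sum_mq^{m(m+1)}$. They do not vanish, by the triple product formula.

For $\epsilon\in\{0,1\}^\rho$ and all choices of signs, consider the functions
and constants
\begin{gather}
\vartheta(\pm\gamma^\epsilon x),\qquad
\bigl(2S_\pm(1)\vartheta(\pm\gamma^\epsilon)\bigr)^{-1},\label{eq:list0}\\
\lambda\ell(\pm\gamma^\epsilon x),\qquad
\lambda^2X(\pm w\gamma^\epsilon x),\qquad
\lambda^3Y(\pm w\gamma^\epsilon x),\qquad
\lambda^2E_2,\qquad\lambda^4E_4.\label{eq:list1}
\end{gather}
They are holomorphic at $x=1$. Let $\xi^{(0)}$ be the tuple of values of
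\eqref{eq:list0} at $x=1$, and let $\xi^{(1)}$ be the tuple of values of both
lists.

\begin{lemma}\label{lem:fields}
For $i=0,1$, the entries of $\xi^{(i)}$ are algebraic over $K_i$.
\end{lemma}

\begin{proof}
The numbers $\lambda^2X(-1)$ and $\lambda^2X(\pm w)$ are the roots of the cubic
defining the curve $y^2=4t^3-\lambda^4E_4t/12+\lambda^6E_6/216$ over $K_0$. The
number $\vartheta(-1)^4$ is a quotient of two differences of these roots. We
also have $\vartheta(1)=1$ and $\ell(\pm1)=0$. Comparing divisors and the
values at $x=1$, and then differentiating, gives
\[
\vartheta(\pm x)^2=-\vartheta(\pm1)^2\,h(x)\bigl(X(x)-X(\mp w)\bigr),\qquad
\ell(\pm x)=L(x)+\frac{Y(x)}{2\bigl(X(x)-X(\mp w)\bigr)} .
\]
Evaluating at $x=\gamma^\epsilon$, $\epsilon\ne0$, proves the assertion for the
values of $\vartheta$ and $\lambda\ell$. The values of $\lambda^2X$ and
$\lambda^3Y$ in \eqref{eq:list1} are coordinates of translates, by points of
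order two, of points of the curve that are algebraic over $K_0$.
\end{proof}

The next lemma shows that the order of differentiation and the size of the
point contribute additively to the degree.

\begin{lemma}\label{lem:ladder}
Let $s,t\ge0$, and let $l\in\Z^\rho$ have entries in $[0,2^s]$. Then
$(24\cdot2^s\lambda)^t\,(\partial^t\vartheta)(\gamma^l)$ has type
\[
\Bigl(2\cdot4^s+t,\ \ 4^s+t\log\bigl(C(4^s+t)\bigr)\Bigr)
\]
with respect to $\xi^{(1)}$, and with respect to $\xi^{(0)}$ if $t=0$.
\end{lemma}

\begin{proof}
We claim that $\vartheta(\pm\gamma^lx^{2^s})$ is a polynomial over $\Z$ in the
list \eqref{eq:list0}, of degree at most $(4^{s+1}-1)/3$ and length at most
$2^{4^s-1}$. This is clear for $s=0$. For $s\ge1$ write $l=l'+l''$, where
$l',l''$ have entries in $[0,2^{s-1}]$ and $\epsilon=l'-l''\in\{0,1\}^\rho$.
Apply \eqref{eq:jacobi} to $\gamma^{l'}x^{2^{s-1}}$ and
$\gamma^{l''}x^{2^{s-1}}$. The second factor on its left side is the constant
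$\vartheta(\pm\gamma^\epsilon)$. We obtain
$\vartheta(\pm\gamma^lx^{2^s})$ as a signed sum of eight terms. Each is the
product of a constant from \eqref{eq:list0} and four functions of the preceding
step. The claim follows by induction.

By \eqref{eq:ode}, the derivation $24\lambda\partial$ sends each member of
\eqref{eq:list0} and \eqref{eq:list1} to a polynomial over $\Z$ of degree at
most two in these lists. It therefore raises the degree of a polynomial by at
most one, and multiplies its length by at most $C$ times its degree. Apply it
$t$ times to $\vartheta(\gamma^lx^{2^s})$ and set $x=1$.
\end{proof}

\subsection{The Hankel matrix}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For part (1) put $T=D^2$, $\rho'=\rho+2$ and $\xi=\xi^{(1)}$. For part (2) put
$T=1$, $\rho'=\rho$ and $\xi=\xi^{(0)}$. In both cases $\rho'\ge3$. Fix a small
$\eta>0$, and set
\[
I=1,\qquad Z=D^\rho T=D^{\rho'},\qquad R=D^{\rho\eta},\qquad
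N=\lceil D^{1+\eta}\rceil .
\]
Thus $U=D^{2\rho'}$ and $B=D^{\rho'-\rho\eta}$. Take
\[
\Sigma=\{\gamma^l:0\le l_i<N\},\qquad
\varphi_{l,t}(x)=\lambda^t(\partial^t\vartheta)(\gamma^lx)
\quad(0\le l_i<D,\ 0\le t<T).
\]

Assumption (a) is immediate. By \eqref{eq:dio}, distinct points of $\Sigma$ are
at distance at least $\exp(-CN^2)$. Since $N^2\le B$ for small $\eta$ and large
$D$, assumption (b) holds. The coefficient of $x^\nu$ in $\varphi_{l,t}$ is
\[
\theta(-w)^{-1}\,w^{\nu^2}\,\lambda^t\nu^t(\gamma^l)^\nu .
\]
It is at most $\exp(CD^2\log D-c\nu^2)$, which gives (c). For (d), apply
Lemma~\ref{lem:vandermonde} to the transposed matrix, with the $D^\rho$ points
$\gamma^l$, multiplicity $T$, and $CD^2$ in place of $B$. For every $z\in k^Z$
it gives an integer $0\le\nu<Z$ such that
\[
\Bigl|\sum_{l,t}z_{l,t}\lambda^t\nu^t(\gamma^l)^\nu\Bigr|
\ge\exp(-CZD^2)\|z\| .
\]
As $D^2\le Z$ and $|w^{\nu^2}|\ge\exp(-CZ^2)$, assumption (d) follows.

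The entry of $H$ in row $(\gamma^{l'},t')$ and column $(l,t)$ is
$\lambda^t(\partial^{t+t'}\vartheta)(\gamma^{l+l'})$. Choose $s$ with
$2N\le2^s<4N$, and let $\Delta$ multiply this row by
$(24\cdot2^s)^{2T}\lambda^{t'}$. The logarithm of the absolute value of this
factor is $O(D^2\log D)=O(U/R^2)$. By Lemma~\ref{lem:ladder}, the entries of
$\Delta H$ have type $(CN^2,CN^2\log N)$.

Apply Corollary~\ref{cor:machine}, with $\rho\eta$ in place of $\eta$ and with
\[
\omega=2\rho',\qquad \delta=\sigma=2+3\eta,\qquad \kappa=\rho'-2 .
\]
The left side of \eqref{eq:final} is $2-3(\rho'-1)\eta$, so the inequality
holds for small $\eta$. Hence $\trdeg\Q(\xi)\ge\rho'-1$, and
Lemma~\ref{lem:fields} gives both assertions.
\end{proof}

\subsection{Algebraic points of an elliptic curve}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $\Gamma$ be generated by $\gamma_1,\dots,\gamma_r$. For $l\ne0$, the number
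$\lambda^2X(\gamma^l)$ is the abscissa of a point of $\mathcal E$ over a fixed
number field. By the theory of the N\'eron-Tate height, its logarithmic height
is $O(\max_i|l_i|^2)$. Therefore $|X(\gamma^l)|\le\exp(C\max_i|l_i|^2)$. Since
$X$ has a pole at $1$, this gives \eqref{eq:dio}. By
Theorem~\ref{thm:B}(2), $\trdeg K_0\ge r-1$.

All generators of $K_0$ other than the $\lambda^{-2}h(\gamma)$ are algebraic.
The addition formulas for the sigma function give
\[
h(xy)\,h(x/y)=h(x)^2h(y)^2\bigl(X(x)-X(y)\bigr)^2,\qquad
h(x^2)=-h(x)^4\,Y(x)^2,
\]
and $h(x^{-1})=h(x)$. Send $\gamma\ne1$ to the class of $\lambda^{-2}h(\gamma)$
in $\bC^\times/\overline\Q{}^\times$, and send $1$ to the trivial class. The
displayed formulas show that this map on $\Gamma$ satisfies the parallelogram
law. Its target is a $\Q$ vector space, so the map is a quadratic form. It is
thus determined by its values at the $\gamma_i$ and the $\gamma_i\gamma_j$ with
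$i<j$. Hence $K_0$ is algebraic over the field generated by the numbers in the
statement.
\end{proof}

\end{document}
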